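\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cj}[2]{{}^{#1}#2}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Simple groups of every commutator width]
{Finitely presented infinite simple groups of every commutator width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every positive integer $n$ is shown to be the commutator width of an infinite simple group of type $F_\infty$, which can be taken $2$-generated and $(2n+7)$-boundedly simple. Width $1$ is realised by Thompson's group $V$, and in fact by every simple vigorous group. The other widths are realised by groups of piecewise linear homeomorphisms of the circle. The same method shows that the elements of Thompson's group $T$ which are not commutators are precisely its involutions.
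\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ore's conjecture of 1951 \cite{Ore}, proved by Liebeck, O'Brien, Shalev and Tiep \cite{LOST}, says that non-abelian finite simple groups have commutator width $1$. Infinite simple groups can have infinite commutator width, as Barge and Ghys showed in 1992 \cite{BG}.

In 2007, Muranov \cite{Mur} gave finitely generated examples. He also constructed, for each $n$, a finitely generated $(2n+2)$-boundedly simple group whose commutator width lies between $n+1$ and $2n+2$. Both results have since acquired finitely presented counterparts. Caprace and Fujiwara \cite{CF} found finitely presented simple groups of infinite commutator width. Hyde and Lodha \cite{HL} found, for each $N\ge2$, an infinite boundedly simple group of type $F_\infty$ whose commutator width is finite and at least $\lfloor N/4\rfloor$.

These results do not tell which integers occur as widths. In this paper it is shown that all of them do.

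\begin{definition}
Write $[x,y]=xyx^{-1}y^{-1}$ and $\cj xy=xyx^{-1}$. For $f\in[G,G]$, the least number of commutators with product $f$ is the \emph{commutator length} $\cl(f)$. The supremum of these lengths is the \emph{commutator width} $\cw(G)$. A nontrivial group is \emph{$m$-boundedly simple} if, whenever $x\ne1$, each element is a product of at most $m$ conjugates of $x^{\pm1}$. A group is of \emph{type $F_\infty$} if it has a classifying space with finitely many cells in each dimension; such a group is finitely presented.
\end{definition}

\begin{theorem}\label{t:main}
For every integer $n\ge1$, there is an infinite $2$-generated $(2n+7)$-boundedly simple group $G$ of type $F_\infty$ with
\[
\cw(G)=n.
\]
\end{theorem}

Together with \cite{CF}, this shows that the set of commutator widths of finitely presented infinite simple groups is $\{1,2,3,\dots\}\cup\{\infty\}$. Like all finitely presented simple groups, the examples have decidable word problem. Muranov's groups are in addition torsion-free and have decidable conjugacy problem. Neither property is claimed here, and the existence of torsion-free groups as in Theorem~\ref{t:main} is left open.

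The case $n=1$ comes from an analogue of Ore's conjecture for the \emph{vigorous} groups of Bleak, Elliott and Hyde \cite{BEH}. The simple vigorous groups include Thompson's group $V$, the derived subgroups of the Higman--Thompson groups $V_m$, the Brin--Thompson groups, and R\"over's group. For the first two of these, Gal and Gismatullin \cite{GG} had bounded the width by $3$.

\begin{theorem}\label{t:vigorous}
Every element of a simple vigorous group is a commutator.
\end{theorem}

For $n\ge2$, the example is $G_{4n-5}$, a member of a sequence of groups $G_N$ of circle homeomorphisms defined in Section~\ref{s:groups}. An element $f$ of $G_N$ has a rotation number in $\R/N\Z$, whose distance from $0$ is denoted by $\norm f$. For Thompson's group $T$ the same notation is used with $N=1$.

\begin{theorem}\label{t:length}
Let $G$ be $T$ or one of the groups $G_N$, let $f\in G\setminus\{1\}$, and let $n\ge1$.
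\begin{enumerate}
\item If $\cl(f)\le n$, then $\norm f\le2n-1$.
\item If $\norm f<2n-1$, then $\cl(f)\le n$, except possibly when $f$ has finite order $q$ and $\norm f=2n-1-1/q$.
\end{enumerate}
\end{theorem}

Thus $\cl(f)=\lceil(\norm f+1)/2\rceil$ whenever $f$ has infinite order and $\norm f$ is not an odd integer. Part~(1) is the Milnor--Wood inequality. Part~(2) is a counterpart, for finitely presented groups, of the theorem of Eisenbud, Hirsch and Neumann \cite{EHN} on arbitrary homeomorphisms. The exception in it cannot be dropped:

\begin{theorem}\label{t:T}
An element of Thompson's group $T$ is a commutator if and only if it is not an involution. Moreover, $\cw(T)=2$.
\end{theorem}

The groups $G_N$ are modelled on those of Hyde and Lodha, to whom the idea of tying slopes to winding modulo $N$ is due. Slopes involving two primes are used here so that the subgroups compactly supported in arcs are perfect.

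The main difficulty lies in the sharp upper bounds. An element $cb^{-1}$ is a commutator as soon as $b$ and $c$ are conjugate. In a full homeomorphism group, conjugators can be built by infinite repetition, as in \cite{EHN}, but the groups considered here do not allow this. Instead, $b$ and $c$ are chosen to fix small sets pointwise. A shrunken copy of $c$ is inserted into the fixed set of $b$, and a shrunken copy of $b$ into the fixed set of $c$, which makes the two elements conjugate. The resulting error is cancelled by carrying it along a closed chain of orbits of $b$ and $c$. On the circle this chain also runs along an orbit of $f$, and the exceptional elements of Theorem~\ref{t:length} are those for which a suitable orbit is missing.

\section{Construction of the groups}\label{s:groups}

All actions are on the left. If $G$ acts faithfully on $X$ and $Z\subset X$, then $G[Z]$ denotes the subgroup fixing $X\setminus Z$ pointwise. Conjugacy in $G$ is denoted by $\sim$.

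\subsection{Groups acting on the circle}\label{s:circle}

Let either $\lambda=3$ and $N\ge1$, or $\lambda=2$ and $N=1$. Put
\[
A=\Z\bigl[\tfrac1{2\lambda}\bigr],\qquad
\Lambda=\langle2,\lambda^N\rangle\le\R_{>0},\qquad
D=\{\,x\in\R\mid\lambda^x\in A\,\}.
\]
A \emph{$D$-interval} is a non-degenerate compact interval with endpoints in $D$. An increasing homeomorphism between $D$-intervals is \emph{admissible} if, in the coordinate $\lambda^x$, it is piecewise linear with slopes in $\Lambda$ and with finitely many breakpoints, all in $A$. Let $z(x)=x+1$. The set $D$ is dense and $z$-invariant, and conjugation by $z$ preserves admissibility.

\begin{definition}
Let $\tilde G$ be the group of all homeomorphisms of $\R$ that commute with $z$, preserve $D$, and are admissible on every $D$-interval. Let $G$ be its image in the homeomorphism group of $X=\R/\Z$. For $\lambda=3$, this group $G$ is denoted by $G_N$.
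\end{definition}

For $\lambda=2$ the group $G$ is conjugate to $T$, by the change of coordinate $i+s\mapsto2^i(1+s)$, where $i\in\Z$ and $0\le s<1$.

The translation $z^i$ lies in $\tilde G$ if and only if $\lambda^i\in\Lambda$, that is, if and only if $N$ divides $i$. Hence $G=\tilde G/\langle z^N\rangle$. A \emph{lift} of an element of $G$ means a preimage in $\tilde G$.

Let $\tau(f)=\lim_k f^k(0)/k$ be the translation number. Recall that $f(x)-x$ takes the value $\tau(f)$ at some point, and that $f^k(x)=x+r$ with $r\in\Z$ and $k\ge1$ implies $\tau(f)=r/k$. The translation numbers of the lifts of $f\in G$ form a coset of $N\Z$. Define
\[
\norm f=\min\{\,\abs{\tau(\tilde f)}\mid\tilde f\text{ is a lift of }f\,\}\in[0,N/2].
\]

For subsets of $\R$, the notation $P<Q$ means that every point of $P$ is less than every point of $Q$.

\begin{lemma}[Interpolation Lemma]\label{l:interp}
Let $P_1<\dots<P_r<P_1+1$ and $Q_1<\dots<Q_r<Q_1+1$, where for each $i$ the sets $P_i$ and $Q_i$ are both $D$-intervals or both points of $D$. Then some element of $\tilde G$ maps each $P_i$ onto $Q_i$. Its restrictions to the intervals among the $P_i$ may be prescribed to be any admissible maps.
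\end{lemma}

\begin{proof}
An interval with endpoints in $A$ can be cut into pieces of length $(2\lambda)^{-Nk}\in\Lambda$, for large $k$. Halving a piece increases the number of pieces by one and keeps their lengths in $\Lambda$. So any two such intervals can be cut into equally many pieces with lengths in $\Lambda$, and these can be matched by affine maps. Hence any two $D$-intervals are related by an admissible map. Use such maps on the gaps between the $P_i$, and extend periodically.
\end{proof}

A \emph{$D$-arc} is the image in $X$ of a $D$-interval of length less than $1$. If $O\subset X$ is an open arc which is not dense, then $G(O)$ denotes the union of the groups $G[E]$ over all $D$-arcs $E\subset O$.

If $f\in G$ fixes an arc pointwise, then any lift of $f$ agrees on an interval with some $z^i$, and so $z^i\in\tilde G$. Thus $f$ has a lift which is the identity over that arc. Consequently, for each $D$-arc $E$, the group $G[E]$ is isomorphic to the group $F(A,\Lambda)$ of increasing piecewise linear homeomorphisms of $[0,1]$ with breakpoints in $A$ and slopes in $\Lambda$. This group is of type $F_\infty$ by the results of Brown \cite{Bro} and Stein \cite{Ste}.

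\subsection{Groups acting on the Cantor set}

\begin{definition}[\cite{BEH}]
A group $G$ of homeomorphisms of the Cantor set $X$ is \emph{vigorous} if, for every clopen $Z\subset X$ and all non-empty proper clopen subsets $B,C$ of $Z$, some element of $G[Z]$ maps $B$ into $C$.
\end{definition}

A simple vigorous group $G$ has the following properties, by \cite[Proposition~5.4 and Theorem~4.18]{BEH}; see also \cite[Section~2.1]{BDHH}.
\begin{enumerate}
\item[(V1)] For every non-empty proper clopen set $Z$, the group $G[Z]$ is non-abelian simple, hence perfect.
\item[(V2)] If $g_1,\dots,g_r\in G$, and if $Z_1,\dots,Z_r$ and $g_1Z_1,\dots,g_rZ_r$ are two partitions of $X$ into non-empty clopen sets, then some element of $G$ agrees with $g_i$ on $Z_i$ for all $i<r$.
\end{enumerate}
A third property follows from the definition.
\begin{enumerate}
\item[(V3)] Let $B_1,\dots,B_r$ and $C_1,\dots,C_r$ be two families of pairwise disjoint non-empty clopen subsets of a clopen set $Z$, with $\bigcup B_i\ne Z$. Then some element of $G[Z]$ maps each $B_i$ into $C_i$.
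\end{enumerate}
Indeed, split each $C_i$ into non-empty clopen sets $C_i'$ and $C_i''$. Choose $v\in G[Z]$ mapping $\bigcup B_i$ into $C_1''$. Then move each $vB_i$ into $C_i'$ by an element of $G[vB_i\cup C_i']$; these elements have disjoint supports.

\section{Conjugation Lemmas}

In this section $G$ is any group of permutations of a set $X$. The first lemma is a standard computation; compare Dennis and Vaserstein \cite{DV}, and Burago, Ivanov and Polterovich \cite{BIP}.

\begin{lemma}[Telescoping Lemma]\label{l:tel}
Let $s\in G$, and let $Z,sZ,\dots,s^rZ$ be pairwise disjoint. Put $Z^-=Z\cup\dots\cup s^{r-1}Z$.
\begin{enumerate}
\item Suppose that $e_0,\dots,e_r\in G[Z]$ and $e_r\cdots e_1e_0=1$. Then the element $e=\prod_i\cj{s^i}{e_i}$ equals $[w,s]$ for some $w\in G[Z^-]$. In other words, $es=\cj ws$.
\item If $d$ is a product of $r$ commutators of elements of $G[Z]$, then $d[u,v]=[w,s]$ for some $w\in G[Z^-]$ and $u,v\in G[sZ^-]$.
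\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $w=\prod_{i<r}\cj{s^i}{(e_i\cdots e_0)}$ and compare $w\cdot\cj s{w^{-1}}$ with $e$ on each set $s^iZ$. For (2), write $d^{-1}=e_r\cdots e_1$ with $e_i=[u_i,v_i]$. Apply (1) with $e_0=d$, and put $u=\prod_i\cj{s^i}{u_i}$ and $v=\prod_i\cj{s^i}{v_i}$.
\end{proof}

The next lemma is the common core of Theorems \ref{t:vigorous} and~\ref{t:length}.

\begin{lemma}[Exchange Lemma]\label{l:exch}
Let $U\subset W\subset X$. Suppose that $\sigma\in G$ maps $W$ into $U$, and that some $a\in G[X\setminus U]$ maps $X\setminus W$ into $W$. Then for any $b$ and $c$ in the derived subgroup of $G[X\setminus W]$, there exist $k,w\in G[W]$ such that
\[
b\,k\,\cj\sigma w\sim c\,k\,w.
\]
\end{lemma}

\begin{proof}
Put $S=W\setminus U$. Since $a$ fixes $U$ pointwise and moves $X\setminus W$ off itself, both $a$ and $a^{-1}$ map $X\setminus W$ into $S$. Hence $\beta=\cj ab$ and $\gamma=\cj{a^{-1}}c$ lie in the derived subgroup of $G[S]$.

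The sets $\sigma^iS\subset\sigma^iW\setminus\sigma^{i+1}W$, $i\ge0$, are pairwise disjoint, and they lie in $U$ for $i\ge1$. By Lemma~\ref{l:tel}(2), there are $w\in G[W]$ and $u,v\in G[U]$ with
\[
w^{-1}\cdot\cj\sigma w=[w^{-1},\sigma]=\beta^{-1}\gamma\,[u,v].
\]
Put $k=\beta u^{-1}w^{-1}$. As $G[S]$ commutes with $G[U]$,
\[
kw=\beta u^{-1},\qquad k\,\cj\sigma w=\gamma\cdot vu^{-1}v^{-1}.
\]
Conjugation by $v^{-1}$ takes $b\,k\,\cj\sigma w$ to $b\gamma u^{-1}$. Conjugation by $a$ takes the latter to $\beta cu^{-1}=c\beta u^{-1}=ckw$.
\end{proof}

\section{Commutators in vigorous groups}

\begin{proposition}\label{p:vig}
If $G$ is simple and vigorous and $f\in G\setminus\{1\}$, then $f$ is the product of an element and a conjugate of its inverse.
\end{proposition}

\begin{proof}
Take a non-empty clopen set $O$ with $O\cap fO=\varnothing$. Choose pairwise disjoint non-empty clopen subsets $W,W',P,P'$ of $O$, not covering $O$, such that $f^2W\cap W'=\varnothing$. Let $U$ be a non-empty proper clopen subset of $W$.

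Apply (V2) to $W$, $W'$, $f^{-1}W'$ and the complement of their union, with the elements $1,f^{-1},f,1$. This gives an element $b$ which is the identity on $W$ and agrees with $f^{-1}$ on $W'$.

The sets $fW$, $P$, $f^{-1}W'$, $P'$ are pairwise disjoint, lie in $X\setminus(W\cup W')$, and do not cover it. The sets $f^{-1}P$, $W'$, $P'$, $f^{-1}U$ are pairwise disjoint and lie in $Z=X\setminus(W\cup f^{-1}W')$, which is the image of $X\setminus(W\cup W')$ under $b$. By (V3), after multiplying $b$ on the left by an element of $G[Z]$, one has in addition
\[
b(fW)\subset f^{-1}P,\quad bP\subset W',\quad
b(f^{-1}W')\subset P',\quad bP'\subset f^{-1}U.
\]
Put $c=fb$, $t=bc^2$, and $\sigma=cb^2t$. Then $c$ fixes $W'$ pointwise, and
\[
cW=fW,\quad c^2W\subset P,\quad tW\subset W',\quad
b^2tW\subset P',\quad\sigma W\subset U.
\]
Both $b$ and $c_0=\cj{t^{-1}}c$ lie in $G[X\setminus W]$, which is perfect by (V1). An element $a$ as in the Exchange Lemma exists because $G$ is vigorous. So there are $k,w\in G[W]$ with $b\,k\,\cj\sigma w\sim c_0kw$. Define
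\[
e=(k\,\cj\sigma w)\cdot\cj t{(wk)}\cdot\cj{c^2}{(k^{-1})}\cdot\cj{b^2t}{(w^{-1})}.
\]
The four factors are supported in $W$, $W'$, $P$, $P'$ respectively, so they commute.

Apply Lemma~\ref{l:tel}(1) to $b$ and the set $c^2W$. This set and its first three images under $b$ lie in $P$, $W'$, $f^{-1}W'$, $P'$ respectively. Take for $e_0,\dots,e_3$ the conjugates by $c^2$ of $k^{-1}$, $wk$, $1$, $w^{-1}$. This accounts for the last three factors of $e$. The conjugator provided by the lemma is supported outside $W$, and hence
\[
eb\sim k\,\cj\sigma w\,b=b\,k\,\cj\sigma w.
\]

Next apply Lemma~\ref{l:tel}(1) to $c$ and the set $c^{-1}W$. The sets $c^{-1}W$, $W$, $cW$, $c^2W$ are pairwise disjoint, because $W$ misses $cW$, $c^2W$, and $c^3W=ftW$. They all miss $tW$, which $c$ fixes pointwise. Take for $e_0,\dots,e_3$ the conjugates by $c^{-1}$ of $\cj\sigma{(w^{-1})}$, $k\,\cj\sigma w$, $1$, $k^{-1}$. This accounts for all factors of $e$ but the second, and hence
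\[
ec\sim\cj t{(wk)}\,c=\cj t{(c_0wk)}\sim c_0kw.
\]
Therefore $ce\sim ec\sim eb\sim be$, while $f=(ce)(be)^{-1}$.
\end{proof}

\section{Simplicity and finiteness properties}

In this section and the next, $G$ and $\tilde G$ are as in Subsection~\ref{s:circle}. The first lemma concerns a type of group studied in general by Bieri and Strebel \cite{BS}; a direct proof is included.

\begin{lemma}\label{l:perfect}
The groups $G(O)$ are perfect.
\end{lemma}

\begin{proof}
Let $K$ be the group of piecewise linear homeomorphisms of $\R$ which are the identity near $-\infty$, have slopes in $\Lambda$, and have finitely many breakpoints, all in $A$. Let $H$ be its subgroup of compactly supported elements. The group $K$ is generated by the maps $e_{p,\mu}$, for $p\in A$ and $\mu\in\Lambda$, which are the identity to the left of $p$ and have slope $\mu$ to the right of $p$. By the proof of Lemma~\ref{l:interp}, it contains for each $p\in A$ an element $t_p$ which is the translation by $p$ on $[0,\infty)$. Taking germs at $+\infty$ gives $K/H\cong A\rtimes\Lambda$.

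On any compact interval, an element of $K$ agrees with an element of $H$. Hence $Q=H/[H,H]$ is central in $\bar K=K/[H,H]$. The preimage $B\le\bar K$ of $A$ is abelian, because $A$ is locally cyclic. Conjugation by $e_{0,2}$ is an automorphism $\delta$ of $B$ which is trivial on $Q$ and is multiplication by $2$ on $B/Q$. In additive notation, $B_0=(\delta-1)B$ is therefore a complement of $Q$ in $B$.

The images of the maps $e_{0,\mu}$ form an abelian subgroup $L$ of $\bar K$, which normalises $B_0$. The subgroup $B_0L$ meets $Q$ trivially. It contains the image of each generator $e_{p,\mu}=\cj{t_p}{e_{0,\mu}}$, since the image of $t_p$ lies in $QB_0$. Thus $B_0L=\bar K$ and $Q=1$, so $H$ is perfect.

In the coordinate $\lambda^x$, the group $G(O)$ is the subgroup of $H$ compactly supported in some open interval $J$. Write an element $h$ of this subgroup as a product of commutators in $H$. Conjugate the expression by an element of $H$ which fixes the support of $h$ pointwise and moves the supports of all entries into a compact part of $J$.
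\end{proof}

Say that $x\in\tilde G$ \emph{has step} $r\in\Z$ if $r<x(p)-p<r+1$ for some $p\in\R$. An element can have several steps, and it has at least one unless it is a power of $z$. If $x$ has step $r$, then $x^{-1}$ has step $-r-1$.

\begin{lemma}\label{l:move}
Let $x_1,\dots,x_m\in\tilde G$ have steps $r_1,\dots,r_m$, with sum $R$. Let $P=[p,p']$ and $Q=[q,q']$ be $D$-intervals of length less than $1$ such that
\[
p'+R<q,\qquad q'<p+R+m.
\]
Then every admissible map $\psi\colon P\to Q$ is the restriction of a product $y_m\cdots y_1$, where $y_i$ is conjugate to $x_i$ in $\tilde G$.
\end{lemma}

\begin{proof}
If $m=1$, then $P<Q-R<P+1$. Choose a $D$-interval $P_0$ with $P_0<x_1P_0-R<P_0+1$, and an admissible map $\chi\colon P\to P_0$. By interpolation, some $y\in\tilde G$ equals $\chi$ on $P$ and $x_1\chi\psi^{-1}$ on $Q$. Then $y^{-1}x_1y=\psi$ on $P$.

If $m>1$, the open intervals
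\[
(p'+R-r_m,\ p+R-r_m+m-1)\quad\text{and}\quad(q'-r_m-1,\ q-r_m)
\]
intersect. Factor $\psi$ through a $D$-interval in their intersection, and use induction.
\end{proof}

\begin{proposition}\label{p:simple}
The group $G$ is $(\lfloor N/2\rfloor+10)$-boundedly simple.
\end{proposition}

\begin{proof}
Let $x\in\tilde G$ have nontrivial image in $G$, and let $r$ be a step of $x$. Put $\alpha=r+1/2$ and $M=\lfloor N/2\rfloor+2$. The distance $\alpha_0$ from $\alpha$ to $N\Z$ satisfies $1/2\le\alpha_0\le N/2$, so $M\alpha_0>N/4$. Hence every point of $\R/N\Z$ is within $N/4$ of some $i\alpha$ with $\abs i\le M$.

A given element of $G$ thus has a lift $f$ with $\abs{f(0)-i\alpha}\le N/4$ for such an $i$. Take $m\in\{M-1,M\}$ of the same parity as $i$. Then $\abs i\le m$ and $m/2>N/4$. For $(m+i)/2$ copies of $x$ and $(m-i)/2$ copies of $x^{-1}$, the sum of the steps is $R=i\alpha-m/2$, so $R<f(0)<R+m$. By Lemma~\ref{l:move}, a product of $m$ conjugates of $x^{\pm1}$ agrees with $f$ near $0$.

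It remains to write an element $h$ of some $G(O)$ as a product of $8$ conjugates of $x^{\pm1}$. By Lemma~\ref{l:perfect}, $h$ is a product of commutators in $G[E]$ for a $D$-arc $E\subset O$. Interpolation gives $s\in G(O)$ with any required number of the arcs $E,sE,s^2E,\dots$ pairwise disjoint. By Lemma~\ref{l:tel}(2), $h$ is a product of two commutators in $G[E']$ for some $D$-arc $E'$. By Lemma~\ref{l:move}, a conjugate $y$ of $x$ moves $E'$ off itself. For $u,v\in G[E']$ one then has $[u,v]=[[u,y],v]$, which is a product of $4$ conjugates of $x^{\pm1}$.
\end{proof}

\begin{proposition}\label{p:finite}
The group $G$ is of type $F_\infty$ and is $2$-generated.
\end{proposition}

\begin{proof}
By interpolation, $G$ is transitive on the $r$-element subsets $\Sigma$ of $D/\Z$, for each $r\ge1$. A lift of an element fixing $\Sigma$ pointwise shifts all points over $\Sigma$ by the same integer. Its residue modulo $N$ defines a homomorphism on the pointwise stabiliser of $\Sigma$, with kernel $F(A,\Lambda)^r$. So the setwise stabiliser of $\Sigma$ is of type $F_\infty$.

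Thus $G$ acts on a contractible complex, the full simplex on $D/\Z$, with finitely many orbits of cells in each dimension and with stabilisers of type $F_\infty$. By Brown's criterion \cite{Bro}, $G$ is of type $F_\infty$.

The proof of $2$-generation adapts a device from \cite{BEH}. Take consecutive $D$-arcs $C_0,C_1,C_2,C_3$ whose union $E$ is a $D$-arc. The group $G[C_1\cup C_2]$ is finitely generated. By Lemma~\ref{l:perfect}, it therefore lies in the group generated by the commutators $[h_i,h_j]$ of finitely many elements $h_1,\dots,h_m\in G[E]$.

Put $q=2^{m+4}$, cut the rest of the circle into consecutive $D$-arcs $C_4,\dots,C_{q-1}$, and choose $s\in G$ with $sC_i=C_{i+1}$ for all $i\in\Z/q\Z$. Put
\[
p_i=2^{i+2},\qquad\zeta=\prod_{i=1}^m\cj{s^{p_i}}{h_i},\qquad
\zeta_i=\cj{s^{-p_i}}\zeta,\qquad K=\langle s,\zeta\rangle.
\]
The differences $p_l-p_i$, $l\ne i$, are distinct non-zero multiples of $4$, less than $q/4$ in absolute value. So for $i\ne j$ the supports of $\zeta_i$ and $\zeta_j$ meet only in $E$, and $[\zeta_i,\zeta_j]=[h_i,h_j]$. Hence $K$ contains every $G[C_i\cup C_{i+1}]$.

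If two open arcs $O_1,O_2$ overlap and their union is not dense, then each element of $G(O_1\cup O_2)$ is conjugated into $G(O_1)$ by an element of $G(O_2)$, or already lies in $G(O_2)$. It follows that $K$ contains every $G(X\setminus C_i)$.

Now let $h\in G$ fix an open arc $J$ pointwise, and choose $i$ with $J\not\subset C_i$. Some $y\in G(X\setminus C_i)$ maps $C_{i+2}$ into $J$. Then $y^{-1}hy\in G(X\setminus C_{i+2})$, so $h\in K$. Such elements $h$ generate a nontrivial normal subgroup, and so $K=G$ by Proposition~\ref{p:simple}.
\end{proof}

\section{Commutators in the groups acting on the circle}

Throughout this section, $n\ge1$ is fixed, and $f\in\tilde G$ satisfies:
\begin{enumerate}
\item[(a)] $f$ is not a power of $z$, and $f(p)>p$ for some $p$;
\item[(b)] $0\le\tau(f)<2n-1$;
\item[(c)] if the image of $f$ in $G$ has finite order $q$, then $\tau(f)\ne2n-1-1/q$.
\end{enumerate}

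\begin{lemma}\label{l:orbit}
There exist $x\in D$, $j\ge0$, and $y\in f^j(x)+\Z$ such that
\[
x<f(x)<y<\min\{f(x)+1,\ x+2n-1\},
\]
and such that $f^{-1}(y)<y$ if $n=1$. Moreover, $j\ne1$, and $j$ can be chosen so that $x,f(x),\dots,f^j(x)$ are distinct modulo $1$.
\end{lemma}

\begin{proof}
The inequalities persist when $x$ is perturbed and $y-f^j(x)$ is kept fixed, so it is enough to find a real $x$. They exclude $j=1$, and the last assertion holds for the least possible $j$.

If $f(x)-x$ is a non-integer in $(0,2n-2)$ for some $x$, take $j=0$ and $y=x+\lceil f(x)-x\rceil$. Assume that there is no such $x$, and put $h=z^{2-2n}f$. Then $0\le\tau(h)<1$ and $h(p)>p$ for some $p$. For $n=1$ this is the hypothesis. For $n\ge2$, the range of $f(x)-x$ is an interval which contains a positive number and is not a single integer, so it must lie in $[2n-2,\infty)$; and $h\ne1$.

It suffices to find $x$ and $y'\in h^j(x)+\Z$ with
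\[
x<h(x)<y'<x+1,\qquad h^{-1}(y')<y',
\]
and to put $y=y'+2n-2$. If $\tau(h)=0$, then $h$ has a fixed point in $(p,p+1)$, and one can take $x=p$ and $y'=h^2(p)$.

Suppose $\tau(h)>0$. Then $h$ and $\psi=zh^{-1}$ both move every point to the right by less than $1$. For each $\xi\in\R$ there is $i\ge1$ with
\[
\psi^i(\xi)\le\xi+1<\psi^{i+1}(\xi).
\]
If the first inequality is strict for some $\xi$, put $x=h^{-1}(\xi)$ and $y'=\psi^{-i}(\xi+1)$. Then $y'\in h^{i+1}(x)+\Z$ and $h(x)=\xi<y'<\psi(\xi)=x+1$, as required.

Otherwise $i=1/\tau(\psi)$ is independent of $\xi$, and $\psi^i=z$. Then the image of $f$ has order $i$ and $\tau(f)=2n-1-1/i$, contrary to~(c).
\end{proof}

Fix such $x$, $y$, and $j$.

\begin{lemma}\label{l:g}
There is a product $g$ of $n-1$ commutators in $\tilde G$ such that
\[
y-1<g(x)<f(x)\quad\text{and}\quad gf^{-1}(y)<y.
\]
\end{lemma}

\begin{proof}
For $n=1$ take $g=1$. Let $n\ge2$ and put $x_1=f^{-1}(y)$, so that $x<x_1<x+1$. The interval $(y-1,f(x))$ meets $(x,x+2n-2)$, and the latter is covered by $(x_1,x+2n-2)$ and $(x_1-1,x+2n-3)$. Choose a $D$-interval $Q\subset(y-1,f(x))$ inside one of these two intervals.

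By interpolation, some $\beta\in\tilde G$ has both steps $0$ and $-1$, and then so does $\beta^{-1}$. Apply Lemma~\ref{l:move} to $2n-2$ elements equal alternately to $\beta$ and $\beta^{-1}$, with $R=0$ or $R=-1$ according to the position of $Q$. The resulting product $g$ maps $[x,x_1]$ onto $Q$, and each consecutive pair of its factors is a commutator.
\end{proof}

\begin{proposition}\label{p:upper}
The image of $f$ in $G$ is a product of $n$ commutators.
\end{proposition}

\begin{proof}
Write $y=f^j(x)+i$, and put $\varphi=g^{-1}f$ and $t=g^{-1}z^if^j$. The homeomorphism $t$ need not lie in $\tilde G$, but it preserves $D$ and induces an element of $G$. By Lemmas \ref{l:orbit} and~\ref{l:g},
\[
x<\varphi(x)<t(x)<x+1,\qquad x<\varphi^{-1}t(x)<t(x).
\]
Choose a $D$-interval $I$ around $x$ so short that
\begin{equation}\label{e:order}
I<\varphi I<tI<I+1,\qquad I<\varphi^{-1}tI<tI,
\end{equation}
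and that $I,fI,\dots,f^jI$ have pairwise disjoint images in the circle. Choose $D$-intervals $W_1<Y$ in $I$, a $D$-interval $W$ in the interior of $W_1$, and a $D$-interval $U$ in the interior of $W$. By \eqref{e:order},
\begin{gather*}
W_1<\varphi^{-1}tW_1<tW_1<tY<W_1+1,\\
W_1<Y<\varphi^{-1}tW_1<\varphi^{-1}(U+1)<W_1+1.
\end{gather*}
By interpolation, there is $b\in\tilde G$ which maps each interval of the first row onto the corresponding interval of the second row, is the identity on $W_1$, and agrees with $\varphi^{-1}$ on $tW_1$. Put $c=\varphi b$.

From now on, all maps and intervals are replaced by their images in $G$ and in $X$. Thus
\[
f=gcb^{-1},\qquad gt=f^j,\qquad b^2tW_1=Y,\qquad c(tY)=U,\qquad cU=\varphi U,
\]
and $c$ fixes $tW_1$ pointwise. The element $\sigma=ctb^2t$ maps $W$ into $U$. Both $b$ and $c_0=\cj{t^{-1}}c$ fix $W_1$ pointwise, so they lie in the perfect group $G(X\setminus W)$. Interpolation gives $a\in G$ which fixes $U$ pointwise and maps $X\setminus W$ into $W$. By the Exchange Lemma, there are $k,w\in G[W]$ with
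\begin{equation}\label{e:conj}
b\,k\,\cj\sigma w\sim c_0kw.
\end{equation}
Define
\begin{gather*}
v=\cj{b^2t}{(w^{-1})}\in G[Y],\qquad\kappa=kv\in G[I],\qquad
e=\cj\sigma w\cdot\cj tw,\\
b'=\kappa\,b\,e,\qquad c'=\cj t\kappa\,c\,e.
\end{gather*}

First,
\[
gc'b'^{-1}=\cj{f^j}\kappa\cdot f\kappa^{-1}
=\cj{f^j}\kappa\cdot\cj f{(\kappa^{-1})}\cdot f.
\]
This element is conjugate to $f$. For $j=0$ that is clear. For $j\ge2$ it follows from Lemma~\ref{l:tel}(1) with $s=f$, $Z=fI$, and $r=j-1$.

Second, $\cj\sigma w$ commutes with $v$ and $b$, so
\[
b'=(k\,\cj\sigma w)\cdot\bigl(\cj{b^2t}{(w^{-1})}\cdot\cj{bt}w\cdot b\bigr).
\]
The set $Z=btW\subset\varphi^{-1}tI$ is disjoint from $bZ\subset Y$ and from $W$. By Lemma~\ref{l:tel}(1), the second factor is conjugate to $b$ by an element of $G[Z]$, which commutes with the first factor. Hence $b'\sim b\,k\,\cj\sigma w$.

Third, $\cj tw$ commutes with $\cj tv$, $c$, and $\cj\sigma w$. Since $\cj{c\sigma}w=\cj{c^2t}{(v^{-1})}$, this gives
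\[
c'=\cj t{(kw)}\cdot\bigl(\cj tv\cdot\cj{c^2t}{(v^{-1})}\cdot c\bigr).
\]
For $Z=tY$, the sets $Z$, $cZ=U$, $c^2Z=\varphi U$ are disjoint from one another and from $tW$, by \eqref{e:order}. Lemma~\ref{l:tel}(1) now gives $c'\sim\cj t{(kw)}\,c\sim c_0kw$.

By \eqref{e:conj}, $b'\sim c'$. So $c'b'^{-1}$ is a commutator, and $f\sim g\cdot c'b'^{-1}$ is a product of $n$ commutators.
\end{proof}

\section{Proof of the theorems}

Theorem~\ref{t:vigorous} is Proposition~\ref{p:vig}. For the other theorems, the Milnor--Wood inequality is used in the following form \cite[Theorem~2.3]{EHN}: if $f$ is a product of $n$ commutators of increasing homeomorphisms of $\R$ commuting with $z$, then $\abs{f(x)-x}<2n-1$ for some $x$. In particular, $\abs{\tau(f)}\le2n-1$.

\begin{proof}[Proof of Theorem~\ref{t:length}]
A product of $n$ commutators in $G$ has a lift which is a product of $n$ commutators in $\tilde G$. This proves~(1). For (2), take a lift $\tilde f$ with $\abs{\tau(\tilde f)}=\norm f$. Outside the excluded case, $\tilde f$ or $\tilde f^{-1}$ satisfies (a)--(c), and Proposition~\ref{p:upper} applies.
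\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $n=1$ take Thompson's group $V$. It is simple and of type $F_\infty$ \cite{Bro}, vigorous and $2$-generated \cite{BEH}, and $9$-boundedly simple \cite[Theorem~1.2]{GG}. By Theorem~\ref{t:vigorous}, $\cw(V)=1$.

For $n\ge2$ take $G=G_N$ with $N=4n-5$. It is infinite, and by Propositions \ref{p:simple} and~\ref{p:finite} it is $(2n+7)$-boundedly simple, $2$-generated, and of type $F_\infty$. Every $f\in G$ satisfies
\[
\norm f\le N/2=2n-5/2,
\]
which is less than $2n-1-1/q$ for all $q\ge2$. So $\cw(G)\le n$ by Theorem~\ref{t:length}(2).

For the opposite inequality, choose $p\in D\cap(0,1)$. By interpolation, some $\tilde f\in\tilde G$ maps $0$ to $p+2n-3$ and $p$ to $2n-2$. Then $\tilde f^2(0)=4n-5$, so the image $f$ of $\tilde f$ satisfies
\[
\norm f=2n-5/2>2(n-1)-1.
\]
By Theorem~\ref{t:length}(1), $\cl(f)\ge n$.
\end{proof}

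\begin{proof}[Proof of Theorem~\ref{t:T}]
Every $f\in T$ has $\norm f\le1/2$. By Theorem~\ref{t:length}(2), $\cl(f)\le2$, and $\cl(f)\le1$ unless $f$ has order $2$. Since $T$ contains involutions, it remains to show that none of them is a commutator.

Two known results are used. Ghys and Sergiescu \cite{GS} constructed a faithful action of $T$ on the circle by orientation-preserving $C^\infty$ diffeomorphisms with an invariant Cantor set. Ghys \cite{Ghy} proved that an orientation-preserving $C^\infty$ action of the fundamental group of a closed surface of genus $\gamma\ge2$, with Euler number $\pm(2\gamma-2)$, is conjugate to a cocompact Fuchsian action. In particular, all its orbits are dense.

Let $T$ act as in \cite{GS}, and suppose that $[a,b]$ is an involution. Choose homeomorphisms $\tilde a,\tilde b$ of $\R$ covering $a,b$. Then $[\tilde a,\tilde b]^2=z^r$ with $r$ odd, and the Milnor--Wood inequality forces $r=\pm1$.

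Map the fundamental group of a one-holed torus onto the dihedral group of order $8$, acting on the vertices of a square. The boundary loop acts as the half-turn. The associated connected $4$-sheeted cover has Euler characteristic $-4$ and two boundary circles, each of degree $2$, so it has genus $2$. Hence, in the free group on $\alpha$ and $\beta$, a product of two conjugates of $[\alpha,\beta]^2$ equals a product of two commutators.

Substituting $\tilde a$ and $\tilde b$ gives elements $a_1,b_1,a_2,b_2\in\langle\tilde a,\tilde b\rangle$ with
\[
[a_1,b_1][a_2,b_2]=z^{\pm2}.
\]
They define a smooth action of the closed surface group of genus $2$ with Euler number $\pm2$. This action preserves a Cantor set, which contradicts the theorem of Ghys.
\end{proof}

\end{document}
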